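\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{subsection}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}[subsection]
\newtheorem{Remark}[Definition]{Remark}
\theoremstyle{plain}
\newtheorem{TheoremIntro}{Theorem}
\newtheorem{Theorem}[Definition]{Theorem}
\newtheorem{Proposition}[Definition]{Proposition}
\newtheorem{Lemma}[Definition]{Lemma}
\newtheorem{Corollary}[Definition]{Corollary}

\newcommand\FF{\mathbb{F}}
\newcommand\KK{\mathbb{K}}
\newcommand\OO{\mathcal{O}}
\newcommand\TT{\mathcal{T}}
\newcommand\SL{\operatorname{SL}}
\newcommand\girth{\operatorname{girth}}
\newcommand\diam{\operatorname{diam}}
\newcommand\tr{\operatorname{tr}}

\title{Girth and diameter of\\modular graphs with joined cusps}
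\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
For every $m\geq 2$, we construct a finite graph with minimum degree at least $3$, girth $4m$ and diameter at most $3m$. This answers two questions of Linial and Simkin: the girth of such a graph can exceed its diameter by an arbitrarily large amount, and even by a constant factor. Both answers remain valid when all degrees lie between $3$ and $6$. The proofs rest on a Riemann--Roch theorem for extended divisors attached to rank two lattices over $\FF_q(t)$.
\end{abstract}

\tableofcontents

\section*{Introduction}

A connected graph of diameter $D$ which is not a tree has girth at most $2D+1$. Cycles attain this bound, but examples become scarce once vertices of degree $2$ are forbidden. The bipartite graphs of girth $2D$ and minimum degree at least $3$ are the thick generalized polygons, and a finite one has $D\leq 8$ by the theorem of Feit and Higman \cite{FH64}. On the other hand, Erd\H{o}s and Sachs \cite{ES63} obtained regular graphs of arbitrarily large girth whose diameter is at most their girth. Therefore the number
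$$\rho:=\limsup_{\girth(X)\to\infty}\frac{\girth(X)}{\diam(X)},$$
where $X$ runs over the finite connected graphs of minimum degree at least $3$, lies between $1$ and $2$. In the last section of \cite{LS21}, Linial and Simkin ask for a better estimate. They also ask whether the difference $\girth(X)-\diam(X)$ is bounded on this class. The largest value that we know of in the literature is $8$, which is attained by the generalized octagons.

The arithmetic constructions of regular graphs of large girth do not answer these questions. The bipartite $d$-regular graphs on $n$ vertices of Lubotzky, Phillips and Sarnak \cite{LPS88} have girth about $\frac43\log_{d-1}n$. Their spectrum only bounds their diameter by about $2\log_{d-1}n$, and Sardari \cite{Sar19} showed that the diameter is at least about $\frac43\log_{d-1}n$ for infinitely many of them. The constant $\frac43$ for the girth was recently raised to $\frac85$ (see \cite[Lemma~5]{KR26} and the reference given there), which is still below the spectral constant $2$.

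In this paper, we prove that $\rho\geq\frac43$. In particular, the difference between girth and diameter is unbounded.

We first sketch the construction (details are in Section~\ref{SEC:GRAPHS}). Let $P\in\FF_q[t]$ be irreducible of degree $m$ and set $\kappa:=\FF_q[t]/P$. The principal congruence subgroup of level $P$ of $\SL_2(\FF_q[t])$ acts on a $(q+1)$-regular tree. The quotient consists of a finite graph $Y$ and of infinite rays, the cusps, which are indexed by the nonzero vectors of $\kappa^2$ modulo $\FF_q^\times$. We remove the rays. Then, for each $\kappa$-line $W\subset\kappa^2$, we add one vertex and join it to all the vertices of $Y$ where a ray indexed by a vector of $W$ was attached. We call the resulting graph $X_{q,m}$.

\begin{TheoremIntro}[Theorem~\ref{MAIN}]
Let $q$ be a prime power and let $m\geq2$. The graph $X_{q,m}$ is bipartite, has fewer than $q^{3m}$ vertices and has minimum degree $q+1$. It satisfies
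$$\girth(X_{q,m})=4m\qquad\text{and}\qquad\diam(X_{q,m})\leq 3m.$$
\end{TheoremIntro}

The added vertices have large degree. Replacing them by trees yields graphs of bounded degree.

\begin{TheoremIntro}[Theorem~\ref{BOUNDED}]
Let $q$ be a prime power, and let $m\geq2$ and $\Delta\geq q^2+q$ be integers. There is a finite graph $X$ whose degrees all lie between $q+1$ and $\Delta$, and such that
$$\girth(X)\geq4m\qquad\text{and}\qquad\diam(X)\leq\left(3+\frac{2\log q}{\log(\Delta-1)}\right)m.$$
\end{TheoremIntro}

For $q=2$ and $\Delta=6$, the girth is at least $1.03$ times the diameter. When $\Delta$ grows, this factor tends to $\frac43$. We do not determine the exact value of $\rho$, and our results say nothing about regular graphs.

Our method comes from the decoding algorithm of Berardini, Caruso and Drain \cite{BCD26} for linearized Algebraic Geometry codes. These authors attach Riemann--Roch spaces to \emph{extended divisors}, that is, to divisors together with subspaces on which the evaluations of a function must vanish. The two halves of their Riemann--Roch theorem \cite[Theorem~2]{BCD26} play complementary roles: in large degree there is a nonzero function localizing the error, and in negative degree the space is zero. In our setting, a vertex of the tree is a class of lattices $M$, which act as divisors, and an added vertex is a subspace $W$. We attach to the pair $(M,W)$ a degree and a space $\Lambda(M,W)\subset\FF_q[t]^2$.

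\begin{TheoremIntro}[Theorem~\ref{RR}]
For any extended divisor $(M,W)$, we have
$$\dim_{\FF_q}\Lambda(M,W)\geq\deg(M,W)+2.$$
Moreover, if $M'$ is homothetic to $M$ and $\deg(M,W)+\deg(M',W)<0$, then $\det(f,f')=0$ for all $f\in\Lambda(M,W)$ and $f'\in\Lambda(M',W)$.
\end{TheoremIntro}

The first assertion provides a localizing vector, which points along a short path from any vertex to $W$. The second one excludes short cycles through $W$. The two thresholds match, so that each added vertex is within \emph{half} the girth of \emph{every} vertex. A bound of this kind on all distances, and not only on most of them, is what the problem requires.

We only need a commutative, rank two counterpart of the theorem of \cite{BCD26}, and we prove it directly. In this form it is essentially the classical existence and uniqueness of Pad\'e approximants, which also underlies the Welch--Berlekamp decoder \cite{WB86}. The graph $Y$ is classical as well: it goes back to Serre \cite[Chapter~II]{Ser80}, and such quotients were studied by Morgenstern \cite{Mor94} and by Gekeler and Nonnengardt \cite{GN95}. We bound its girth by the usual congruence on traces (compare \cite{LPS88,BS94}). Our contribution is the way the cusps are joined, and the resulting estimates.

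\paragraph{Organisation of the paper.}
Section~\ref{SEC:RR} introduces extended divisors, proves the Riemann--Roch theorem and derives from it the structure of the tree. In Section~\ref{SEC:GRAPHS}, we build the graphs and estimate their girth and diameter. Appendix~\ref{APP} describes $X_{q,m}$ in terms of cosets and lists the first parameters.

\section{Riemann--Roch theorem on the tree of lattices}\label{SEC:RR}

Let $\FF:=\FF_q$ and $R:=\FF[t]$. Let $\KK_\infty:=\FF((t^{-1}))$ be the completion of $\FF(t)$ at infinity. The degree extends to $\KK_\infty$, and $\OO:=\FF[[t^{-1}]]$ is the ring of elements of degree at most $0$.

We fix an integer $m\geq2$ and a monic irreducible polynomial $P\in R$ of degree $m$. We set $\kappa:=R/P$ and $V:=\kappa^2$, and we denote by $\varepsilon:R^2\to V$ the evaluation at $P$, that is, the reduction modulo $P$. A \emph{line} of $V$ always means a $\kappa$-line. It has dimension $m$ over $\FF$.

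A vector of $R^2$ is \emph{primitive} if its coordinates are coprime. If $f$ is primitive, then $\varepsilon(f)\neq0$. Two primitive vectors $f,f'$ satisfy $\det(f,f')=0$ if and only if $f'\in\FF^\times f$. We write $(e_1,e_2)$ for the standard basis.

\subsection{Lattices and heights}

A \emph{lattice} is an $\OO$-module $M=\OO v\oplus\OO w$, where $(v,w)$ is a basis of $\KK_\infty^2$. Its \emph{degree} is $\deg M:=\deg\det(v,w)$. We have $\deg(t^kM)=\deg M+2k$, and $\dim_\FF M/M'=\deg M-\deg M'$ when $M'\subset M$. The lattices homothetic to $M$ are the $t^kM$ for $k\in\mathbb Z$, and $[M]$ denotes their set.

We use the following facts from \cite[Chapter~II, \S1.1]{Ser80}. The classes $[M]$ are the vertices of a tree $\TT$, in which the neighbors of $[M]$ are the classes of the $q+1$ lattices lying strictly between $t^{-1}M$ and $M$. For any two lattices $M$ and $M'$, there are a basis $(v,w)$ of $M$ and integers $a,b$ such that $(t^av,t^bw)$ is a basis of $M'$. The distance $d([M],[M'])$ in $\TT$ is then $|a-b|$.

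The group $\SL_2(\KK_\infty)$ preserves the degree of lattices. It acts on $\TT$ and respects the bipartition given by the parity of the degree.

\begin{Definition}
The \emph{height} of a nonzero vector $f\in\KK_\infty^2$ at a vertex $x$ of $\TT$ is
$$h_x(f):=\min\{\deg M\mid M\in x,\ f\in M\}.$$
\end{Definition}

The minimum is attained at the unique $M\in x$ such that $f\in M\setminus t^{-1}M$, and $f$ is then part of a basis of $M$. We have $h_{\gamma x}(\gamma f)=h_x(f)$ for $\gamma\in\SL_2(\KK_\infty)$, and
\begin{equation}\label{eq:scale}
h_x(af)=h_x(f)+2\deg a\qquad\text{for }a\in\KK_\infty^\times.
\end{equation}

\begin{Lemma}\label{STEP}
Let $x$ be a vertex and let $f\neq0$. Exactly one neighbor $y$ of $x$ satisfies $h_y(f)=h_x(f)-1$. The $q$ other neighbors satisfy $h_y(f)=h_x(f)+1$.
\end{Lemma}

\begin{proof}
Take $M\in x$ with $f\in M\setminus t^{-1}M$. The lattices $M'$ lying strictly between $t^{-1}M$ and $M$ have degree $\deg M-1$, and exactly one of them contains $f$. For this one, $f\notin t^{-1}M'$, so the height is $\deg M-1$. For the others, $f\in tM'\setminus M'$, so the height is $\deg M+1$.
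\end{proof}

\subsection{Extended divisors}

\begin{Definition}
An \emph{extended divisor} is a pair $(M,W)$, where $M$ is a lattice and $W\subset V$ is either zero or a line. Its \emph{degree} is $\deg(M,W):=\deg M-\dim_\FF W$.

A vector $f\in R^2$ \emph{vanishes on} $W$ if the linear form $\det(\varepsilon(f),-)$ is zero on $W$. The \emph{Riemann--Roch space} of $(M,W)$ is
$$\Lambda(M,W):=\{f\in R^2\cap M\mid f\text{ vanishes on }W\}.$$
\end{Definition}

Every vector vanishes on $W=0$. When $W$ is a line, $f$ vanishes on $W$ if and only if $\varepsilon(f)\in W$.

\begin{Theorem}[Riemann--Roch Theorem]\label{RR}
For any extended divisor $(M,W)$, we have
$$\dim_\FF\Lambda(M,W)\geq\deg(M,W)+2.$$
Moreover, if $M'$ is homothetic to $M$ and $\deg(M,W)+\deg(M',W)<0$, then $\det(f,f')=0$ for all $f\in\Lambda(M,W)$ and $f'\in\Lambda(M',W)$.
\end{Theorem}

\begin{proof}
Choose $k\geq0$ with $M\subset t^k\OO^2$. The space $R^2\cap t^k\OO^2$ has dimension $2k+2$ and the quotient $t^k\OO^2/M$ has dimension $2k-\deg M$. Hence $\dim_\FF(R^2\cap M)\geq\deg M+2$. Vanishing on $W$ imposes at most $\dim_\FF W$ further linear conditions, which proves the inequality.

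For the second assertion, write $M'=t^kM$. Expanding $f$ and $t^{-k}f'$ in a basis of $M$, we get
$$\deg\det(f,f')\leq\deg M+k=\tfrac12(\deg M+\deg M')<\dim_\FF W.$$
If $W=0$, then $\det(f,f')$ is a polynomial of negative degree. If $W$ is a line, it contains $\varepsilon(f)$ and $\varepsilon(f')$, so $\det(f,f')$ is a multiple of $P$ of degree less than $m$. In both cases it is zero.
\end{proof}

We shall apply the theorem in the following form.

\begin{Corollary}\label{RRH}
Let $x$ be a vertex of $\TT$ and let $W\subset V$ be zero or a line.
\begin{enumerate}[(i)]
\item There is a nonzero $f\in R^2$ which vanishes on $W$ and satisfies $h_x(f)\leq\dim_\FF W$.
\item If $f,f'\in R^2$ vanish on $W$ and $\det(f,f')\neq0$, then $h_x(f)+h_x(f')\geq2\dim_\FF W$.
\end{enumerate}
\end{Corollary}

\begin{proof}
For (i), choose $M\in x$ with $\deg(M,W)\in\{-1,0\}$. Then $\Lambda(M,W)\neq0$. For (ii), apply the second assertion of Theorem~\ref{RR} to the lattices of $x$ at which $h_x(f)$ and $h_x(f')$ are attained.
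\end{proof}

\subsection{Levels}

The results of this subsection are the classical description of the action of $\SL_2(R)$ on $\TT$ \cite[Chapter~II, \S1.6]{Ser80}. We deduce them from the case $W=0$ of Corollary~\ref{RRH}.

\begin{Definition}
The \emph{level} of a vertex $x$ is $\ell(x):=-\min\{h_x(f)\mid f\in R^2,\ f\neq0\}$.
\end{Definition}

The minimum exists because $R^2\cap t^{-k}M=0$ for $k$ large. By Equation~\eqref{eq:scale}, it is attained at a primitive vector. The level is invariant under $\SL_2(R)$, and it is nonnegative by Corollary~\ref{RRH}~(i).

If $\ell(x)\geq1$, Corollary~\ref{RRH}~(ii) shows that there is, up to $\FF^\times$, a unique primitive vector of negative height at $x$. We denote it by $f_x$. It satisfies $h_x(f_x)=-\ell(x)$.

\begin{Lemma}\label{LEVEL}
All the neighbors of a vertex of level $0$ have level $1$. A vertex of level $j\geq1$ has one neighbor of level $j+1$ and $q$ neighbors of level $j-1$.
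\end{Lemma}

\begin{proof}
By Lemma~\ref{STEP}, the levels of two adjacent vertices differ by at most $1$. They have distinct parities, since $\ell([M])\equiv\deg M\pmod 2$. This gives the first claim.

Let now $\ell(x)=j\geq1$ and let $y$ be a neighbor of $x$. Every primitive $f\notin\FF^\times f_x$ satisfies $h_x(f)\geq j$ by Corollary~\ref{RRH}~(ii), hence $h_y(f)\geq0$. As $h_y(f_x)\leq0$, we get $\ell(y)=-h_y(f_x)$. We conclude by Lemma~\ref{STEP}.
\end{proof}

For $j\geq0$, we set $x_j:=[\OO e_1\oplus t^{-j}\OO e_2]$. We also set $B_0:=\SL_2(\FF)$ and
$$B_j:=\left\{\begin{pmatrix}a&b\\0&a^{-1}\end{pmatrix}\ \middle|\ a\in\FF^\times,\ b\in R,\ \deg b\leq j\right\}\qquad(j\geq1).$$

\begin{Lemma}\label{ORBIT}
The vertices of level $j$ form the orbit of $x_j$ under $\SL_2(R)$. The stabilizer of $x_j$ in $\SL_2(R)$ is $B_j$.
\end{Lemma}

\begin{proof}
We have $h_{x_j}(e_1)=-j$, so $\ell(x_j)=j$ by Corollary~\ref{RRH}~(ii).

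Conversely, let $\ell(x)=j$. Since $\SL_2(R)$ is transitive on primitive vectors, we may assume that $h_x(e_1)=-j$. Some $M\in x$ then has a basis $(e_1,\,be_1+t^{-j}e_2)$ with $b\in\KK_\infty$. Write $b=b_0+b_1$ with $b_0\in R$ and $b_1\in\OO$. The matrix $\left(\begin{smallmatrix}1&-t^jb_0\\0&1\end{smallmatrix}\right)$ sends $M$ to $\OO e_1\oplus t^{-j}\OO e_2$.

Finally, an element of $\SL_2(R)$ fixes $x_j$ if and only if it preserves this lattice. This means that its diagonal entries have degree at most $0$, its upper right entry has degree at most $j$, and its lower left entry has degree at most $-j$.
\end{proof}

\section{Application to girth and diameter}\label{SEC:GRAPHS}

We keep the notation of Section~\ref{SEC:RR}. Let $\Gamma$ be the kernel of the reduction map from $\SL_2(R)$ to $G:=\SL_2(\kappa)$. This map is surjective, because $G$ is generated by elementary matrices. We denote by $\TT_{<m}$ the subgraph of $\TT$ induced by the vertices of level less than $m$.

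\subsection{The modular graph}

\begin{Lemma}\label{DISPLACE}
Let $\gamma\in\Gamma$, $\gamma\neq1$, and let $x$ be a vertex. If the geodesic from $x$ to $\gamma x$ is contained in $\TT_{<m}$, then $d(x,\gamma x)\geq4m$.
\end{Lemma}

\begin{proof}
Write $\gamma=1+P\eta$, where $\eta$ has entries in $R$. From $\det\gamma=1$, we get
$$\tr\eta=-P\det\eta\qquad\text{and}\qquad\tr\gamma=2-P^2\det\eta.$$

Assume first that $\det\eta\neq0$, so that $\deg\tr\gamma\geq2m$. Let $M\in x$. Since $\deg\gamma M=\deg M$, there are a basis $(v,w)$ of $M$ and an integer $a\geq0$ such that $(t^av,t^{-a}w)$ is a basis of $\gamma M$. Then $\gamma M\subset t^aM$, whence $\deg\tr\gamma\leq a$. Thus $d(x,\gamma x)=2a\geq4m$.

Assume now that $\det\eta=0$. We show that the geodesic leaves $\TT_{<m}$. The matrix $\eta$ is nonzero and nilpotent. Hence there are a primitive vector $f$ and a nonzero $c\in R$ such that
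$$\gamma v=v+cP\det(f,v)\,f\qquad\text{for all }v\in\KK_\infty^2.$$
Any vertex $y$ contains a lattice with a basis $(f,v)$, and then $h_y(f)=\deg\det(f,v)$. It follows that $\gamma$ fixes $y$ if and only if $h_y(f)\leq-\deg(cP)$. Such vertices exist by Lemma~\ref{STEP}, and they all have level at least $m$. Let $y$ be a fixed vertex nearest to $x$. The geodesics from $y$ to $x$ and from $y$ to $\gamma x$ have no common edge, since the first common edge would be fixed by $\gamma$. So $y$ lies on the geodesic from $x$ to $\gamma x$.
\end{proof}

\begin{Definition}
The \emph{modular graph} is $Y:=\Gamma\backslash\TT_{<m}$. The vertices of level $m-1$, in $\TT$ or in $Y$, are called \emph{tips}.
\end{Definition}

Let $x$ be a tip of $\TT$. The class of $\varepsilon(f_x)$ in $(V\setminus\{0\})/\FF^\times$ only depends on the image of $x$ in $Y$. We call it the \emph{label} of this tip of $Y$. The \emph{direction} of the tip is the line of $V$ spanned by its label.

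\begin{Proposition}\label{MODULAR}
The graph $Y$ is finite and simple, and the projection $\TT_{<m}\to Y$ is a covering. Moreover:
\begin{enumerate}[(i)]
\item the tips of $Y$ have degree $q$, and the other vertices have degree $q+1$;
\item every cycle of $Y$ has length at least $4m$;
\item every vertex of $Y$ is within distance $m-1$ of a tip;
\item the label is a bijection from the tips of $Y$ onto $(V\setminus\{0\})/\FF^\times$.
\end{enumerate}
\end{Proposition}

\begin{proof}
By Lemma~\ref{DISPLACE}, the group $\Gamma$ acts freely on the vertices of $\TT_{<m}$, and two vertices of the same orbit are never joined in $\TT_{<m}$ by a path of length $1$ or $2$. So $Y$ is simple and the projection is a covering. Items (i) and (iii) then follow from Lemma~\ref{LEVEL}.

A cycle of $Y$ lifts to a non-backtracking path of $\TT_{<m}$ from some $x$ to $\gamma x$, with $\gamma\in\Gamma$. This path is a geodesic of positive length, so $\gamma\neq1$. Lemma~\ref{DISPLACE} gives (ii).

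For $j<m$, the group $B_j$ injects into $G$. By Lemma~\ref{ORBIT}, the vertices of level $j$ of $Y$ form the $G$-set $G/B_j$. In particular, $Y$ is finite. Finally, the label is $G$-equivariant and sends the image of $x_{m-1}$ to $\FF^\times e_1$. The polynomials of degree at most $m-1$ represent all of $\kappa$, so the stabilizer of $\FF^\times e_1$ in $G$ is exactly $B_{m-1}$. As $G$ is transitive on $V\setminus\{0\}$, we obtain (iv).
\end{proof}

In particular, each of the $q^m+1$ lines of $V$ is the direction of exactly $\frac{q^m-1}{q-1}$ tips.

\subsection{Separation and localization}

The two parts of Corollary~\ref{RRH} now translate into two statements on distances in $Y$.

\begin{Proposition}[Separation]\label{SEP}
A path of $Y$ joining two distinct tips has length at least $2m-2$. If the two tips have the same direction, it has length at least $4m-2$.
\end{Proposition}

\begin{proof}
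Let $n$ be the length of the path. We lift it to a path of $\TT$ joining two tips $x$ and $x'$. Their labels are distinct by Proposition~\ref{MODULAR}~(iv). Hence $f_{x'}\notin\FF^\times f_x$, that is, $\det(f_x,f_{x'})\neq0$. By Lemma~\ref{STEP}, we have
$$h_x(f_x)+h_x(f_{x'})\leq h_x(f_x)+h_{x'}(f_{x'})+n=n-2(m-1).$$
Corollary~\ref{RRH}~(ii) with $W=0$ gives $n\geq2m-2$. If both tips have direction $W$, then $f_x$ and $f_{x'}$ vanish on $W$, and the same corollary gives $n-2(m-1)\geq2m$.
\end{proof}

\begin{Proposition}[Localization]\label{LOC}
Let $W$ be a line of $V$. Every vertex of $Y$ is within distance $2m-1$ of a tip of direction $W$.
\end{Proposition}

\begin{proof}
Let $x$ be a vertex of $\TT_{<m}$. By Corollary~\ref{RRH}~(i), there is a nonzero $g\in R^2$ with $\varepsilon(g)\in W$ and $h_x(g)\leq m$. Write $g=af$ with $a\in R$ and $f$ primitive, and set $h:=h_x(f)$. We have $h\geq-\ell(x)>-m$, and $h+2\deg a\leq m$ by Equation~\eqref{eq:scale}. Thus $h\leq m$ and $\deg a<m$. In particular $P$ does not divide $a$, so $\varepsilon(f)$ spans $W$.

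Set $s:=h+m-1$, so that $0\leq s\leq2m-1$. By Lemma~\ref{STEP}, there is a path $x=y_0,y_1,\ldots,y_s$ in $\TT$ such that $h_{y_i}(f)=h-i$. For $1\leq i\leq s$, we have
$$-(m-1)\leq h_{y_i}(f)\leq m-1.$$
By Corollary~\ref{RRH}~(ii), every primitive $f'\notin\FF^\times f$ then satisfies $h_{y_i}(f')\geq-(m-1)$. Therefore $\ell(y_i)\leq m-1$, and the whole path lies in $\TT_{<m}$. Finally $h_{y_s}(f)=-(m-1)$, so $y_s$ is a tip and $f_{y_s}\in\FF^\times f$. Its image in $Y$ has direction $W$.
\end{proof}

\subsection{Joining the cusps}

\begin{Definition}
Let $k\geq1$. A \emph{completion of depth $k$} of $Y$ is a graph obtained by attaching to $Y$, for each line $W$ of $V$, a rooted tree $S_W$ with the following properties. The leaves of $S_W$ are the tips of direction $W$, and they are all at distance $k$ from the root. The other vertices of $S_W$, called \emph{inner vertices}, are new.

The unique completion of depth $1$ is denoted by $X_{q,m}$, and its roots are called \emph{hubs}.
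\end{Definition}

The trees $S_W$ are pairwise disjoint. In a completion, every vertex of $Y$ has degree $q+1$.

\begin{Proposition}\label{COMPLETION}
Let $X$ be a completion of $Y$ of depth $k\leq m$. Then
$$\girth(X)\geq4m\qquad\text{and}\qquad\diam(X)\leq3m+2(k-1).$$
\end{Proposition}

\begin{proof}
\emph{Girth.} Let $C$ be a cycle of $X$. If $C$ is contained in $Y$, we apply Proposition~\ref{MODULAR}~(ii). Otherwise, since the $S_W$ are disjoint trees, $C$ consists of $p\geq1$ paths of $Y$ alternating with $p$ paths each contained in some $S_W$. Each of these $2p$ paths joins two distinct tips, and those of the second kind have length at least $2$.

If $p=1$, the two ends of the path of $Y$ have the same direction. By Proposition~\ref{SEP}, the length of $C$ is at least $(4m-2)+2=4m$. If $p\geq2$, the same proposition shows that it is at least $p\,((2m-2)+2)\geq4m$.

\medskip

\noindent\emph{Diameter.} By Proposition~\ref{LOC}, every root is within distance $k+2m-1$ of every vertex of $Y$. By Proposition~\ref{MODULAR}~(iii), every vertex of $X$ is within distance $m-1+k$ of some root. Hence two vertices, at least one of which lies in $Y$, are at distance at most $3m+2k-2$.

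Let now $z$ and $z'$ be two inner vertices. We go from $z$ to the root of its tree in at most $k-1$ steps, then to a leaf below $z'$ in at most $k+2m-1$ steps, and then to $z'$ in at most $k$ steps. The total is at most $2m+3k-2$, which is at most $3m+2k-2$ because $k\leq m$.
\end{proof}

\begin{Theorem}\label{MAIN}
Let $q$ be a prime power and let $m\geq2$. The graph $X_{q,m}$ is bipartite, has fewer than $q^{3m}$ vertices and has minimum degree $q+1$. It satisfies
$$\girth(X_{q,m})=4m\qquad\text{and}\qquad\diam(X_{q,m})\leq3m.$$
\end{Theorem}

\begin{proof}
We give level $m$ to the hubs. The parity of the level is then a bipartition. The hubs have degree $\frac{q^m-1}{q-1}\geq q+1$, and all other vertices have degree $q+1$. The number of vertices is $q^m+1+\sum_{j<m}|G|/|B_j|$. Since $|G|=q^m(q^{2m}-1)$, it equals
\begin{equation}\label{eq:count}
q^m+1+\frac{q^{m-1}(q^{2m}-1)}{q^2-1}+\frac{(q^{m-1}-1)(q^{2m}-1)}{(q-1)^2},
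\end{equation}
which is at most $q^m+1+\frac43q^{3m-1}<q^{3m}$.

Proposition~\ref{COMPLETION} with $k=1$ shows that the diameter is at most $3m$ and the girth at least $4m$. By Proposition~\ref{LOC}, a hub is within distance $2m$ of every vertex of $Y$. It is then within distance $2m+1$ of every other hub, hence within distance $2m$ by parity. A breadth-first search tree rooted at a hub thus has depth at most $2m$, and any edge outside this tree closes a cycle of length at most $4m+1$. As the graph is bipartite, its girth is $4m$.
\end{proof}

\begin{Corollary}
For every $\delta\geq3$, the difference $\girth(X)-\diam(X)$ is unbounded on the finite connected graphs $X$ of minimum degree at least $\delta$. Moreover $\rho\geq\frac43$.
\end{Corollary}

\begin{proof}
Fix a prime power $q\geq\delta-1$ and let $m$ tend to infinity in Theorem~\ref{MAIN}.
\end{proof}

The constant $\frac43$ is the exact limit for our family, as the next statement shows.

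\begin{Proposition}
We have $\diam(X_{q,m})\geq3m-3-\log_q(9m+3)$.
\end{Proposition}

\begin{proof}
Let $D\leq3m$ be the diameter and fix a vertex $z$ of level $0$. There are $|G|/|B_0|\geq q^{3m-3}$ vertices of level $0$. A shortest path from $z$ to one of them contains at most one hub, since otherwise its length would be at least $m+2m+m$ by Proposition~\ref{SEP}. We count these paths according to their length $n\geq1$.

At most $(q+1)q^{n-1}$ of them contain no hub. Consider those which reach a hub at step $i$. By Lemma~\ref{LEVEL}, a path which starts to descend must continue down to level $0$. So the $m$ steps leading to the hub form an ascent from level $0$, and the last $m-1$ of them are forced. As the hubs have degree less than $q^m$, the number of such paths is at most
$$(q+1)q^{i-m}\cdot q^m\cdot q^{n-i-1}=(q+1)q^{n-1}.$$
Summing over $i\leq3m$ and $n\leq D$, and counting $z$ itself, we obtain $q^{3m-3}\leq(3m+1)\cdot3q^D$.
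\end{proof}

\subsection{Bounded degrees}

\begin{Lemma}\label{TREE}
Let $\Delta\geq q^2+q$ and $s\geq q+1$ be integers. There is a rooted tree with $s$ leaves, all at the same depth $k\leq\lceil\log_{\Delta-1}s\rceil$, in which every other vertex has degree between $q+1$ and $\Delta$.
\end{Lemma}

\begin{proof}
Set $b:=\Delta-1$, and note that $b\geq2q$. We build the tree layer by layer, starting from the $s_0:=s$ leaves. Suppose that the current layer has $s_i\geq q+1$ vertices.

If $s_i\leq\Delta$, we join them all to a root and stop. Otherwise, we split them into
$$s_{i+1}:=\max\big(\lceil s_i/b\rceil,\,q+1\big)$$
groups whose sizes differ by at most $1$, and we give each group a parent. These sizes are at most $b$. They are at least $q$ because $s_i/s_{i+1}\geq q$: this follows from $s_i>q^2+q$ when $s_{i+1}=q+1$, and from $s_i/s_{i+1}>b/2$ otherwise.

By induction, $s_i\leq\max(\lceil s/b^i\rceil,q+1)$. So the process stops at some $i\leq\lceil\log_bs\rceil-1$, and the depth is $i+1$.
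\end{proof}

\begin{Theorem}\label{BOUNDED}
Let $q$ be a prime power, and let $m\geq2$ and $\Delta\geq q^2+q$ be integers. There is a finite graph $X$ whose degrees all lie between $q+1$ and $\Delta$, and such that
$$\girth(X)\geq4m\qquad\text{and}\qquad\diam(X)\leq\left(3+\frac{2\log q}{\log(\Delta-1)}\right)m.$$
\end{Theorem}

\begin{proof}
We complete $Y$ with copies of the tree of Lemma~\ref{TREE}, for $s=\frac{q^m-1}{q-1}<q^m$. Its depth satisfies $k-1<m\log q/\log(\Delta-1)$, and in particular $k\leq m$. We conclude by Proposition~\ref{COMPLETION}.
\end{proof}

\begin{Remark}
Since $\Delta-1>q^2$, the factor in front of $m$ is always less than $4$. For $q=2$ and $\Delta=6$, it is less than $3.87$. Thus both questions of \cite{LS21} are already settled by graphs whose degrees lie between $3$ and $6$.
\end{Remark}

\appendix
\section{Explicit description of the graphs}\label{APP}

The graph $X_{q,m}$ can be written down without reference to the tree. Let $B_m$ now denote the group of all upper triangular matrices of $G=\SL_2(\FF_{q^m})$, and view $B_0,\ldots,B_{m-1}$ as subgroups of $G$. The vertex set is the disjoint union
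$$G/B_0\ \sqcup\ G/B_1\ \sqcup\ \cdots\ \sqcup\ G/B_m,$$
and the edges join $gB_j$ to $gB_{j+1}$, for $g\in G$ and $0\leq j<m$. Indeed, $x_{j+1}$ is the unique neighbor of level $j+1$ of $x_j$ when $j\geq1$, the group $B_0$ is transitive on the neighbors of $x_0$, and $B_m$ is the stabilizer of the line $\kappa e_1$.

For $m=2$, the graph is $(q+1)$-regular of girth $8$ with $2(q+1)(q^2+1)$ vertices. It meets the Moore bound, so it is the incidence graph of a generalized quadrangle. For $q=m=2$, we recover the Tutte--Coxeter graph. Figure~\ref{fig:table} lists some further values given by Theorem~\ref{MAIN} and Equation~\eqref{eq:count}.

\begin{figure}[ht]
\centering
\begin{tabular}{|c|c|r|c|c|c|}
\hline
$q$ & $m$ & vertices & degree of the hubs & girth & bound on the diameter\\
\hline
$2$ & $2$ & $30$ & $3$ & $8$ & $6$\\
$2$ & $3$ & $282$ & $7$ & $12$ & $9$\\
$2$ & $4$ & $2\,482$ & $15$ & $16$ & $12$\\
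$2$ & $5$ & $20\,834$ & $31$ & $20$ & $15$\\
$2$ & $9$ & $89\,216\,514$ & $511$ & $36$ & $27$\\
$3$ & $2$ & $80$ & $4$ & $8$ & $6$\\
$3$ & $3$ & $2\,303$ & $13$ & $12$ & $9$\\
\hline
\end{tabular}
\caption{Parameters of some of the graphs $X_{q,m}$.}\label{fig:table}
\end{figure}

\end{document}
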